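\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\del}{\partial}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title{Hopf differentials and periods of embedded surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A good part of modern surface theory rests on the fact that a conformal immersion $f$ of a Riemann surface $M$ into $3$-space solves a linear equation of Dirac type. The potential in this equation is a curvature invariant. In Euclidean geometry it is the mean curvature half-density $H|df|$, and in M\"obius geometry it is the Hopf differential
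\[
\kappa\,\tfrac{dz^2}{|dz|}=\frac{II^{(2,0)}}{|df|}\,.
\]
Soliton flows, spectral curves and Pl\"ucker estimates are all obtained by working with the potential in place of the surface \cite{BuPP02,FLPP01,Tai06}. This raises two basic questions. Does the potential determine the surface? And how does the linear theory notice that a surface is embedded?

On the first question, Burstall, Pedit and Pinkall \cite{BuPP02} showed that the Hopf differential determines a surface up to M\"obius transformations unless the surface is isothermic. The exceptions thus include all surfaces of revolution and all surfaces of constant mean curvature. Kamberov \cite{Kam98} studied the Euclidean question within a regular homotopy class, where uniqueness holds generically. For closed immersed surfaces uniqueness fails in both geometries. Bobenko, Hoffmann and Sageman-Furnas \cite{BHS25} have shown that it fails even if, as in Bonnet's original problem, the metric is prescribed as well.

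In this paper we show that the two questions answer each other. With no assumption on curvature, energy, genus or knot type, we prove:

\smallskip
{\em Among the conformal immersions in its regular homotopy class, a closed embedded surface is determined up to M\"obius transformations by its Hopf differential, and up to similarities by its mean curvature half-density.}
\smallskip

\noindent For two conformal embeddings the Euclidean statement needs no condition on regular homotopy, and an inequality suffices: {\em if
\[
\tilde H|d\tilde f|\geq H|df|
\]
with respect to the outward normals, then $\tilde f$ is similar to $f$.} As a consequence the half-density identifies the space of all conformally embedded spheres, modulo similarities, with an open subset of the vector space $C^\infty(S^2)/\R$.

Behind these statements is a function theory for embedded surfaces which closely resembles that of compact Riemann surfaces. View a surface in $S^3\subset\H\P^1$ as a line subbundle $L$ of the trivial bundle $V=\H^2$. We prove that every embedded surface of genus $g$ has
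\[
\dim_\H H^0(V/L)=2\,,\qquad \dim_\H H^0(KL)=2g\,.
\]
The first equation says that embedded surfaces are {\em linearly normal}: they are never projections of full holomorphic curves in a larger $\H\P^n$. The second counts the closed $L$-valued $1$-forms $\omega$, and these satisfy Riemann's bilinear relation
\[
\sum_{n=1}^g\Big\<\int_{a_n}\omega,\int_{b_n}\omega\Big\> >0\qquad(\omega\neq0)\,.
\]
Here $\<\,,\>$ is the indefinite Hermitian form whose null lines make up $S^3$, and the cycles $a_n$ and $b_n$ bound on opposite sides of the surface. An embedded surface therefore has a positive definite, M\"obius invariant period matrix. For a torus this matrix can be seen on the spectral curve, and we obtain conditions which the spectral curve of every embedded torus has to satisfy.

To our knowledge linear normality was previously available in two cases. Bohle, Leschke, Pedit and Pinkall \cite{BLPP12} derived it from the Pl\"ucker formula when $\int H^2<8\pi$. For embedded surfaces with $H>0$ it follows from the eigenvalue estimate of Hijazi and Montiel \cite{HijMon14}, which builds on \cite{HMZ01}. Like these authors we use Witten's integral formula \cite{Wit81} for harmonic spinors. They apply it to the region inside the surface, and Herzlich \cite{Her97} applied it to an exterior region. We use both sides at once, so that the boundary terms cancel and the sign of $H$ plays no role. The comparison of half-densities adapts the gluing of an interior to an exterior due to Miao \cite{Mia02} and Shi and Tam \cite{ShiTam02}. Their boundaries are isometric, whereas ours are only conformally equivalent.

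We begin with the Euclidean Dirac operator, for which the idea takes only a few lines. The next section develops the M\"obius invariant theory of periods. We then prove the uniqueness theorems, and finish with applications to special surface classes and to spectral curves. One point is left open: we do not know whether the assumption on regular homotopy can be removed from the theorem on Hopf differentials.

\section{The Dirac operator of an embedded surface}

\subsection{Spin transformations}
Throughout, $M$ is a compact connected Riemann surface of genus $g$, immersions are smooth, and $\R^3=\Im\H$. A conformal immersion $f:M\to\R^3$ has a unit normal $N$ with $f_y=Nf_x$ in any holomorphic coordinate $z=x+iy$. We write $dN=df\circ S$ and let $H$ be half the trace of $S$, so that the unit sphere with its outward normal has $H=1$.

We first recall some formulas from \cite{KPP98}. The {\em Dirac operator} of $f$ acts on functions $\phi:M\to\H$ by
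\begin{equation}\label{eq:D}
D\phi\,dA=-df\wedge d\phi\,,\qquad\text{that is,}\qquad D\phi=N(e_1\phi_1+e_2\phi_2)\,.
\end{equation}
Here $\phi_1,\phi_2$ are the derivatives along an orthonormal tangent frame $e_1,e_2\in\Im\H$. The operator $D$ is elliptic and commutes with right multiplication by constants. Since
\begin{equation}\label{eq:symmetric}
d(\bar\phi\,df\,\psi)=(\bar\phi\,D\psi-\overline{D\phi}\,\psi)\,dA\,,
\end{equation}
it is self-adjoint for the inner product $(\phi,\psi)=\Re\int_M\bar\phi\psi\,dA$.

If $\tilde f$ is a second conformal immersion of $M$, then locally
\begin{equation}\label{eq:spin}
d\tilde f=\bar\lambda\,df\,\lambda\,,\qquad \tilde N=\lambda^{-1}N\lambda
\end{equation}
for a nowhere vanishing quaternionic function $\lambda$, unique up to sign. The sign can be chosen globally if and only if $f$ and $\tilde f$ induce the same spin structure. This is equivalent to $f$ and $\tilde f$ being regularly homotopic, in $\R^3$ or in $S^3$ \cite{Pin85}. As $d\tilde f$ is closed, \eqref{eq:symmetric} gives
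\[
D\lambda=\rho\lambda
\]
for a real function $\rho$ on $M$. Substituting $\lambda\,d\phi=d(\lambda\phi)-d\lambda\,\phi$ in the definition of $\tilde D$, we find
\begin{equation}\label{eq:covariance}
\bar\phi\,\tilde D\phi\;d\tilde A=\overline{\lambda\phi}\,(D-\rho)(\lambda\phi)\,dA\,.
\end{equation}
To identify $\rho$, note from \eqref{eq:D} that $D(N\phi)=-2HN\phi-ND\phi$. Putting $\phi=\tilde N$ in \eqref{eq:covariance} therefore gives $\tilde H|\lambda|^2=H+\rho$, or
\begin{equation}\label{eq:rho}
\tilde H|d\tilde f|=H|df|+\rho\,|df|\,.
\end{equation}

\subsection{The two sides of a surface}
For a quaternionic $1$-form $\alpha=\sum\alpha_n dx_n$ on a domain in $\R^3$ we put
\[
\tr\alpha=i\alpha_1+j\alpha_2+k\alpha_3\,.
\]
The Dirac operator of $\R^3$ is $\Dir\Phi=\tr d\Phi$, and $\Dir^2=-\triangle$. If $x$ denotes the identity map of $\Im\H$, multiplying out gives
\begin{equation}\label{eq:null}
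\bar\alpha\wedge dx\wedge\alpha=(|\tr\alpha|^2-|\alpha|^2)\,dx_1\wedge dx_2\wedge dx_3\,.
\end{equation}

Now let $f$ be an embedding and identify $M$ with its image. The complement has two components $\Omega_\pm$, labelled so that $N$ points from $\Omega_+$ into $\Omega_-$. Apply Stokes' theorem to $\bar\Phi\,dx\wedge d\Phi$. By \eqref{eq:D} and \eqref{eq:null} this gives the flat case of Witten's formula,
\begin{equation}\label{eq:Witten}
\int_{\Omega_\pm}\big(|d\Phi|^2-|\Dir\Phi|^2\big)=\pm(\Phi,D\Phi)\,.
\end{equation}
On the unbounded side we assume here that $\Phi$ is bounded and $d\Phi=O(|x|^{-3})$, so that large spheres contribute nothing in the limit.

Given a closed embedded surface, not necessarily connected, we call a function {\em piecewise smooth} if it is smooth up to the boundary on each side.

\begin{lemma}\label{lem:potential}
Let $p:\R^3\to\H$ be piecewise smooth with compact support. Then there is a continuous, piecewise smooth function $\Psi$ with $\Dir\Psi=p$ off the surface, $\Psi=O(|x|^{-2})$ and $d\Psi=O(|x|^{-3})$.
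\end{lemma}
\begin{proof}
The Newton potential $u$ of $p$ is of class $C^1$ and solves $-\triangle u=p$. It is piecewise smooth by elliptic regularity for transmission problems \cite[Chapter 4]{McL00}. Take $\Psi=\Dir u$.
\end{proof}

\begin{theorem}\label{thm:kernel}
If $f:M\to\R^3$ is an embedding, then the kernel of $D$ consists of the constants.
\end{theorem}
\begin{proof}
The equation $df\wedge d\phi=0$ does not depend on the orientation, so we may assume that $\Omega_+$ is bounded. Extend a solution $\phi$ smoothly over $\overline\Omega_+$. Apply Lemma~\ref{lem:potential} with $p=-\Dir\phi$ on $\Omega_+$ and $p=0$ on $\Omega_-$, and put $\Phi_+=\phi+\Psi$ on $\Omega_+$ and $\Phi_-=\Psi$ on $\Omega_-$. Then
\[
\Dir\Phi_\pm=0\,,\qquad \phi=\Phi_+-\Phi_-\quad\text{on }M\,,
\]
which is the Plemelj decomposition of Clifford analysis \cite{GilMur91}. From \eqref{eq:Witten} and the self-adjointness of $D$ we get
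\[
\int_{\Omega_+}|d\Phi_+|^2+\int_{\Omega_-}|d\Phi_-|^2
=(\Phi_+,D\Phi_+)-(\Phi_-,D\Phi_-)=(\Phi_++\Phi_-,D\phi)=0\,.
\]
Hence $\Phi_+$, $\Phi_-$ and $\phi$ are constant.
\end{proof}

\section{Holomorphic differentials and their periods}
The proof just given concerns the exact form $d\phi$. We now carry it over to closed forms. The energy on the two sides then no longer vanishes, but is given by a M\"obius invariant expression in the periods.

\subsection{The quaternionic model}
Following \cite{BFLPP02}, we equip the right vector space $V=\H^2$ with the Hermitian form
\[
\<v,w\>=\bar v_1w_2+\bar v_2w_1
\]
of signature $(1,1)$. Its null lines make up $S^3=\R^3\cup\{\infty\}$, and its isometry group ${\bf Sp}(1,1)$ acts as the group of orientation preserving M\"obius transformations. A conformal immersion $f:M\to\R^3$ becomes the bundle of null lines
\[
L=\begin{pmatrix}f\\1\end{pmatrix}\H\subset V\,.
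\]
Two M\"obius invariant vector spaces are attached to $L$.

A section of $V/L$ is {\em holomorphic} if it has a lift $v:M\to V$ whose derivative takes values in $L$. We identify sections of $V/L$ with functions $s:M\to\H$ by $s=v_1-fv_2$. Then $s$ is holomorphic if and only if
\begin{equation}\label{eq:holomorphic}
ds=df\,\phi\quad\text{for some }\phi\,,\qquad\text{or equivalently}\qquad s_x+Ns_y=0\,.
\end{equation}
The space $H^0(V/L)$ of these sections always contains $1$ and $f$.

A {\em holomorphic differential} is a closed $V$-valued $1$-form with values in $L$. These are the forms
\begin{equation}\label{eq:differential}
\omega=\begin{pmatrix}f\beta\\ \beta\end{pmatrix}\qquad\text{with}\qquad d\beta=0\,,\quad df\wedge\beta=0\,.
\end{equation}
As usual, we denote the space of holomorphic differentials by $H^0(KL)$.

If $s$ satisfies \eqref{eq:holomorphic} then $df\wedge d\phi=0$. Theorem~\ref{thm:kernel} thus gives linear normality:

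\begin{theorem}\label{thm:normal}
For an embedding $f$, every holomorphic section of $V/L$ has the form $s=fa+b$ with $a,b\in\H$. In particular $\dim_\H H^0(V/L)=2$.
\end{theorem}

\subsection{The bilinear relations}
In the following lemma the surface need not be connected.

\begin{lemma}\label{lem:energy}
Let $\Omega_+\subset\R^3$ be a bounded domain with smooth oriented boundary $\Sigma$, and let $\Omega_-=\R^3\setminus\overline\Omega_+$. Let $\omega\neq0$ be a holomorphic differential on $\Sigma$. Its cohomology class is uniquely of the form $[\omega_+]-[\omega_-]$ with $[\omega_\pm]\in H^1(\overline\Omega_\pm,V)$, and
\[
-\int_\Sigma\<\omega\wedge\omega_+\>
\]
is real and positive.
\end{lemma}
\begin{proof}
The decomposition is given by the Mayer--Vietoris sequence of $\R^3$. The integral depends only on the class of $\omega_+$, so we are free to choose representatives. A closed form on $\Omega_-$ is exact outside a large ball, and we take $\omega_-$ to vanish there. After adding an exact form to $\omega_+$ we have $\omega=\omega_+-\omega_-$ as forms on $\Sigma$. Write
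\[
\omega_\pm=\begin{pmatrix}\gamma_\pm\\ \alpha_\pm\end{pmatrix}\,,\qquad\text{so that}\qquad
\gamma_+-\gamma_-=f\beta\,,\quad \alpha_+-\alpha_-=\beta\quad\text{on }\Sigma\,.
\]
Next apply Lemma~\ref{lem:potential} with $p=-\tr\alpha_\pm$ and add $d\Psi$ to both $\alpha_+$ and $\alpha_-$. As $\Psi$ is continuous, the equations on $\Sigma$ still hold. We now have
\[
\tr\alpha_\pm=0\,,\qquad \alpha_-=O(|x|^{-3})\,.
\]

The forms $\theta_\pm=x\alpha_\pm-\gamma_\pm$ have the same pull-back to $\Sigma$, and $d\theta_\pm=dx\wedge\alpha_\pm$. By \eqref{eq:null},
\[
d(\bar\alpha_\pm\wedge\theta_\pm)=-\bar\alpha_\pm\wedge dx\wedge\alpha_\pm=|\alpha_\pm|^2\,dx_1\wedge dx_2\wedge dx_3\,.
\]
Stokes' theorem and $\overline{f\beta}=-\bar\beta f$ then give
\[
\int_{\Omega_+}|\alpha_+|^2+\int_{\Omega_-}|\alpha_-|^2
=\int_\Sigma\bar\beta\wedge(f\alpha_+-\gamma_+)=-\int_\Sigma\<\omega\wedge\omega_+\>\,.
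\]
The left hand side is positive because $\alpha_+-\alpha_-=\beta\neq0$ on $\Sigma$.
\end{proof}

We return to an embedding $f:M\to S^3$ with sides $\Omega_\pm$. The kernels of the maps $H_1(M)\to H_1(\overline\Omega_\pm)$ are complementary, and each is isotropic for the intersection form. Hence there is a canonical homology basis with $a_m\cdot b_n=\delta_{mn}$ in which $a_1,\dots,a_g$ bound in $\overline\Omega_-$ and $b_1,\dots,b_g$ bound in $\overline\Omega_+$. We collect the periods of a closed $V$-valued form $\omega$ in the vectors
\[
A=\Big(\int_{a_n}\omega\Big)\in V^g\,,\qquad B=\Big(\int_{b_n}\omega\Big)\in V^g\,,
\]
and extend $\<\,,\>$ to $V^g$ by summation. For two closed forms we then have the classical formula
\begin{equation}\label{eq:Riemann}
\int_M\<\omega\wedge\omega'\>=\<A,B'\>-\<B,A'\>\,.
\end{equation}

\begin{theorem}\label{thm:periods}
Let $f:M\to S^3$ be a conformal embedding.
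\begin{enumerate}
\item Holomorphic differentials satisfy the bilinear relations
\[
\<A,B'\>=\<B,A'\>\,,\qquad \<A,B\> >0\quad\text{for }\omega\neq0\,.
\]
\item For any choice of $\infty$ off the surface, every class in $H^1(M,\H)$ contains exactly one closed form $\beta$ with $df\wedge\beta=0$. Thus $\dim_\H H^0(KL)=2g$.
\item Every $A\in V^g$ is the vector of $a$-periods of exactly one holomorphic differential.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Since $L$ is null, $\<\omega\wedge\omega'\>$ vanishes identically, and \eqref{eq:Riemann} gives the first relation. The second is M\"obius invariant, so we may assume $\infty\in\Omega_-$. The form $\omega_-$ of Lemma~\ref{lem:energy} has no $a$-periods and $\omega_+$ has no $b$-periods. Hence $\omega_+$ has the periods $(A,0)$, and \eqref{eq:Riemann} gives $-\int_M\<\omega\wedge\omega_+\>=\<B,A\>$. This number is positive by the lemma.

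(2) Uniqueness is Theorem~\ref{thm:kernel}. Given a closed form $\beta_0$, the form $\beta=\beta_0+d\phi$ satisfies $df\wedge\beta=0$ if and only if
\[
D\phi\,dA=df\wedge\beta_0\,.
\]
The right hand side has integral zero, so it is orthogonal to the kernel of $D$. As $D$ is elliptic and self-adjoint, there is a solution $\phi$.

(3) The map $\omega\mapsto A$ is injective by (1), and both spaces have dimension $2g$.
\end{proof}

\subsection{The period matrix}
By Theorem~\ref{thm:periods} the equation
\[
B=\Pi A
\]
defines an endomorphism $\Pi$ of $V^g$, the {\em period matrix} of the embedded surface. It is self-adjoint for $\<\,,\>$, the form $\<A,\Pi A\>$ is positive definite, and ${\bf Sp}(1,1)$ acts on $\Pi$ by conjugation. Like the modulus of a plane annulus, it increases with the domain.

\begin{theorem}
Let $M$ and $M'$ be disjoint embedded surfaces in $\R^3$ with outward normals. Suppose that $M'$ encloses $M$ and that the region $W$ between them is a product $M\times[0,1]$, which we use to identify their homology bases. Then
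\[
\<A,\Pi'A\> >\<A,\Pi A\>\qquad\text{for all }A\neq0\,.
\]
\end{theorem}
\begin{proof}
Let $\omega$ and $\omega'$ be the holomorphic differentials on $M$ and $M'$ with $a$-periods $A$. Together they form a holomorphic differential on $\del W=M'-M$. Let $\omega_+$ be the pull-back of $\omega$ to $W$. It agrees with $\omega$ on $M$. On $M'$ the form $\omega_+-\omega'$ has no $a$-periods, so its class extends over the outside of $M'$. Lemma~\ref{lem:energy}, applied to $W$, therefore gives
\[
0<-\int_{M'}\<\omega'\wedge\omega_+\>+\int_M\<\omega\wedge\omega\>=\<\Pi'A,A\>-\<A,\Pi A\>\,.\qedhere
\]
\end{proof}

\section{The invariants which determine an embedded surface}

\subsection{The Hopf differential}
In a holomorphic coordinate with $|df|^2=e^{2u}|dz|^2$, the Hopf differential of \cite{BuPP02} is
\[
\kappa=e^{-u}\,f_{zz}\cdot N=-\tfrac14e^u(S_{11}-S_{22}-2iS_{12})\,.
\]
It is unchanged by orientation preserving M\"obius transformations and changes sign under the others. It is well known to be the potential of the holomorphic bundle $V/L$ \cite{BFLPP02}. We need this fact in explicit form.

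Choose locally a unit quaternionic function $F$ with
\[
f_x=e^uFjF^{-1}\,,\qquad f_y=e^uFkF^{-1}\,,\qquad N=FiF^{-1}\,.
\]
The equations of this frame are
\begin{align*}
2F^{-1}F_x&=-u_y\,i+e^u(S_{11}k-S_{12}j)\,,\\
2F^{-1}F_y&=u_x\,i+e^u(S_{12}k-S_{22}j)\,,
\end{align*}
and they combine to
\[
2(F^{-1}F_x+iF^{-1}F_y)=-(u_x+iu_y)-4\bar\kappa k\,.
\]
If we write $s=e^{u/2}F\psi$ and $\psi_{\bar z}=\tfrac12(\psi_x+i\psi_y)$, the derivatives of $u$ cancel and we obtain
\begin{equation}\label{eq:potential}
s_x+Ns_y=2e^{u/2}F\,(\psi_{\bar z}-\bar\kappa\,k\,\psi)\,.
\end{equation}

\begin{theorem}\label{thm:Hopf}
Let $f:M\to S^3$ be a conformal embedding and let $\tilde f:M\to S^3$ be a conformal immersion regularly homotopic to $f$. Suppose that
\[
\tilde\kappa=\mu\kappa
\]
for a constant $\mu\in S^1$. Then $\tilde f=T\circ f$ for a M\"obius transformation $T$ of $S^3$. Unless $f$ is a round sphere, $\mu=1$ or $\mu=-1$ according to whether $T$ preserves or reverses orientation.
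\end{theorem}
\begin{proof}
Choose $\infty$ off both surfaces. Then \eqref{eq:spin} holds with a globally defined $\lambda$, and we may choose the frame of $\tilde f$ so that
\[
e^{\tilde u/2}\tilde F=\bar\lambda\,e^{u/2}F\,.
\]
Write $\mu=e^{2it}$. Since $k$ anticommutes with $i$, a function $\psi$ solves $\psi_{\bar z}=\bar\kappa k\psi$ if and only if $e^{-it}\psi$ solves the same equation with $\tilde\kappa$ in place of $\kappa$. By \eqref{eq:potential}, left multiplication by the nowhere vanishing global function
\[
R=\bar\lambda\,Fe^{-it}F^{-1}=\bar\lambda\,e^{-tN}
\]
therefore maps $H^0(V/L)$ onto $H^0(V/\tilde L)$. The latter space contains $\tilde f$ and $1$. By Theorem~\ref{thm:normal} there are constants with $\tilde f=R(fa+b)$ and $1=R(fc+d)$, so that
\[
\tilde f=(fc+d)^{-1}(fa+b)\,.
\]
The vectors $(a,b)$ and $(c,d)$ are linearly independent because $\tilde f$ is not constant. Hence $\tilde f=T\circ f$ for a M\"obius transformation $T$ of $S^4=\H\cup\{\infty\}$.

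The surface $f(M)$ lies in both $S^3$ and $T^{-1}S^3$. If it is not a round sphere, these two $3$-spheres coincide. Then $T$ restricts to $S^3$, and $\kappa\not\equiv0$ gives the claim about $\mu$. If it is a round sphere, then $\tilde f\circ f^{-1}$ is a conformal diffeomorphism between round $2$-spheres and so extends to a M\"obius transformation of $S^3$.
\end{proof}

Embeddedness cannot be dropped. For $p^2+q^2=1$ the conformal immersions
\[
(x,y)\mapsto(pe^{iqx},qe^{ipy})\in S^3
\]
all have the same constant Hopf differential. Those with $(p,q)=(\tfrac35,\tfrac45)$ and $(\tfrac5{13},\tfrac{12}{13})$ are defined on $\R^2/(130\pi\Z)^2$. They wind $(52,39)$ and $(60,25)$ times around their images. These numbers agree modulo $2$, so the two immersions are regularly homotopic. But their images have different conformal types and so are not M\"obius congruent.

\subsection{The mean curvature half-density}
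By a similarity we mean one which preserves orientation. If two conformal immersions have the same half-density then $D\lambda=0$ by \eqref{eq:rho}. Thus Theorem~\ref{thm:kernel} gives at once:

\begin{theorem}\label{thm:half}
Let $f:M\to\R^3$ be a conformal embedding and let $\tilde f$ be a conformal immersion regularly homotopic to $f$ with $\tilde H|d\tilde f|=H|df|$. Then $\tilde f$ and $f$ differ by a similarity.
\end{theorem}

The two tori of a Bonnet pair from \cite{BHS25} are related by a global spin transformation, so here too the embeddedness is needed. When both surfaces are embedded we can say considerably more.

\begin{theorem}\label{thm:comparison}
Let $f,\tilde f:M\to\R^3$ be conformal embeddings, and let the normal of $f$ point outward. If
\[
\tilde H|d\tilde f|\geq H|df|\,,
\]
then $\tilde f$ and $f$ differ by a similarity. In particular, any two conformal embeddings of $M$ with the same mean curvature half-density are similar.
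\end{theorem}
\begin{proof}
The last statement follows from the first, since reversing the orientation of $M$ reverses both normals and both half-densities.

Let $\lambda$ be as in \eqref{eq:spin}. It is now defined only up to sign, and $\rho\geq0$ by \eqref{eq:rho}. Let $\Omega_-$ be the unbounded side of $f$. Let $\tilde\Omega_+$ be the side of $\tilde f$ out of which $\tilde N$ points, which for the moment may be bounded or not. Gluing the closures in $S^3$ of these two domains along $M$, we get a closed oriented $3$-manifold $X$.

{\em A metric on $X$.} Choose positive functions $w_-$ on $\Omega_-$ and $w_+$, $m$ on $\tilde\Omega_+$, smooth up to the boundary, such that
\[
w_-=1\,,\quad w_+=m=|\lambda|\quad\text{on }M\,,\qquad\quad
w_\pm=|x|\,,\quad m=1\quad\text{near }\infty\,.
\]
The metrics $w_\pm^{-4}|dx|^2$ extend smoothly over $\infty$, and both induce $|df|^2$ on $M$. We define the smooth structure of $X$ along $M$ by their geodesic collars. The two metrics then fit together to a Lipschitz metric on $X$.

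Like every oriented $3$-manifold, $X$ has a spin structure \cite{LawMic89}, and we fix one. On each side the rescaled Euclidean frame lifts locally to this spin structure, uniquely up to sign. A spinor field on $X$ is thus represented, away from $\infty$, by sections $\Psi_\pm$ of $\H\otimes\ell_\pm$, where $\ell_\pm$ are flat real line bundles with holonomy in $\{\pm1\}$. Along $M$ the two frames differ by the rotation $y\mapsto\lambda y\lambda^{-1}$. Hence $\lambda$ is a section of $\H\otimes\ell_+\otimes\ell_-$, and the matching condition is
\[
\Psi_-=\tfrac{\lambda}{|\lambda|}\Psi_+\quad\text{on }M\,.
\]
By conformal covariance \cite{Hit74}, the Dirac operator of $X$ is given on the two sides by $\Dir_X\Psi=w_\pm^4\,\Dir(w_\pm^{-2}\Psi_\pm)$.

{\em A modified Dirac operator.} Define $P:W^{1,2}(X)\to L^2(X)$ on spinor fields by
\[
P\Psi=m^{-1}\Dir_X(m\Psi)\quad\text{on }\tilde\Omega_+\,,\qquad P\Psi=\Dir_X\Psi\quad\text{on }\Omega_-\,.
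\]
It differs from $\Dir_X$ by a bounded term of order zero. Thus $P$ is elliptic, with Lipschitz leading coefficients and bounded lower order coefficients. Such operators satisfy the elliptic estimate and are semi-Fredholm. Deform the metric linearly to a smooth one, and the additional term to zero. This joins $P$ within the same class to a smooth self-adjoint Dirac operator, so $P$ is Fredholm of index zero.

To a spinor field $\Psi\in W^{1,2}(X)$ we associate
\begin{equation}\label{eq:Phi}
\Phi_+=mw_+^{-2}\Psi_+\,,\qquad \Phi_-=w_-^{-2}\Psi_-\,.
\end{equation}
The equation $P\Psi=0$ and the matching condition then read
\begin{equation}\label{eq:transmission}
\Dir\Phi_\pm=0\,,\qquad \Phi_-=\lambda\Phi_+\quad\text{on }M\,.
\end{equation}
The factor $m$ was inserted to make the last condition fit \eqref{eq:covariance}.

{\em The energy identity.} Formulas \eqref{eq:covariance} and \eqref{eq:Witten} are quadratic, so they are not affected by the signs $\ell_\pm$. In integrated form they extend by density to sections which are locally $W^{1,2}$ up to $M$, with traces in $W^{1/2,2}(M)$. Let $\Phi_\pm$ be such a solution of \eqref{eq:transmission}, bounded near $\infty$ and with $d\Phi_\pm=O(|x|^{-3})$. Then
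\[
\int_{\tilde\Omega_+}|d\Phi_+|^2=(\Phi_-,(D-\rho)\Phi_-)
=-\int_{\Omega_-}|d\Phi_-|^2-\int_M\rho\,|\Phi_-|^2dA\,.
\]
Since $\rho\geq0$, both $\Phi_+$ and $\Phi_-$ are parallel.

Suppose that $P\Psi=0$. Then $\Psi$ is smooth near $\infty$, so $\Phi_\pm=O(|x|^{-2})$. As $\Phi_\pm$ is harmonic, $d\Phi_\pm=O(|x|^{-3})$, and the energy identity applies. The parallel section $\Phi_-$ decays and hence vanishes, and then so does $\Phi_+$. Thus $P$ is injective, and therefore surjective.

{\em Conclusion.} The complement of a ball is simply connected. We can therefore choose a smooth section $\chi$ of $\H\otimes\ell_-$ which vanishes near $M$ and is parallel of unit length near $\infty$. Solve
\[
P\Psi=-w_-^4\,\Dir\chi\quad\text{on }\Omega_-\,,\qquad P\Psi=0\quad\text{on }\tilde\Omega_+\,,
\]
define $\Phi_\pm$ by \eqref{eq:Phi}, and add $\chi$ to $\Phi_-$. The result solves \eqref{eq:transmission}, with $\Phi_-=\chi+O(|x|^{-2})$, and the energy identity applies as before. So $\Phi_\pm$ are parallel and $|\Phi_-|=1$. Hence $\lambda=\Phi_-\Phi_+^{-1}$ is locally constant on $M$, and by \eqref{eq:spin} the surfaces differ by a similarity.
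\end{proof}

\subsection{Coordinates on the space of embedded spheres}
In genus zero there are no periods, and the uniqueness theorem has an existence counterpart. Let $\mathcal{E}$ be the space of conformal embeddings $S^2\to\R^3$ with outward normal, modulo similarities, with the $C^\infty$ topology. We write
\[
H|df|=U\,|df_0|\,,
\]
where $f_0$ is the round unit sphere.

\begin{theorem}
The map $f\mapsto U+\R$ is a homeomorphism of $\mathcal{E}$ onto an open subset of $C^\infty(S^2)/\R$.
\end{theorem}
\begin{proof}
The map is continuous. If two functions $U$ differ by a constant then one dominates the other, so the map is injective by Theorem~\ref{thm:comparison}. It remains to find a continuous right inverse near the image of a given $f$.

Put $e=|df_0|/|df|$. For a real function $\delta$ the operator $e^{-1}D-\delta$ is self-adjoint with respect to $e\,dA$. By Theorem~\ref{thm:kernel} it has a quaternionically simple eigenvalue $0$ when $\delta=0$. For small $\delta$ it thus has a single eigenvalue $t$ near $0$. Projecting the constant $1$ to the eigenspace gives a solution of
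\[
D\lambda=(\delta+t)e\lambda
\]
which depends continuously on $\delta$ in $C^\infty$ and equals $1$ for $\delta=0$. By \eqref{eq:symmetric} the form $\bar\lambda\,df\,\lambda$ is closed. It integrates to a conformal immersion close to $f$, hence to an embedding. By \eqref{eq:rho} its half-density is $(U+\delta+t)|df_0|$.
\end{proof}

\section{Applications to integrable surface geometry}

\subsection{Associated families and soliton spheres}
Recall from \cite{BuPP02} that isothermic and constrained Willmore surfaces come in associated families, whose members in general have M\"obius holonomy. The $T$-transforms of an isothermic surface have the same Hopf differential and pairwise distinct Schwarzian derivatives. In the family of a constrained Willmore surface the Hopf differentials are $\mu\kappa$ with $\mu\in S^1$. Theorem~\ref{thm:Hopf} covers both cases.

\begin{corollary}
Let $f:M\to S^3$ be an embedded isothermic or constrained Willmore surface, other than a round sphere. Apart from $f$ itself and its mirror image at $\mu=-1$, no member of the associated family closes up to an immersion of $M$ regularly homotopic to $f$.
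\end{corollary}

The bilinear relations also show how the surfaces fail to close. Suppose that $f$ is isothermic with respect to a global holomorphic quadratic differential. The differential of its Christoffel dual is then a closed $\R^3$-valued form $\beta\neq0$ with $df\wedge\beta=\beta\wedge df=0$, see \cite{KPP98}. The $T$-transforms are generated by the closed $\mathfrak{sp}(1,1)$-valued form
\[
\eta=\begin{pmatrix}f\\1\end{pmatrix}\beta\,\begin{pmatrix}1&-f\end{pmatrix}\,.
\]
If $f$ is embedded, $\eta v$ is a non-zero holomorphic differential for every non-zero $v\in V$. Therefore
\[
\sum_{n=1}^g\Big\<\int_{a_n}\eta v,\int_{b_n}\eta v\Big\> >0\,.
\]
In particular no null line is invariant under all periods of $\eta$. In other words, the M\"obius vector fields which give the infinitesimal holonomy of the family have no common zero in $S^3$.

Next recall the Pl\"ucker estimate \cite{FLPP01}. A linear system $E\subset H^0(V/L)$ of dimension $n+1$ satisfies
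\[
\tfrac1{4\pi}\int_M(H^2-\det S)\,dA\geq(n+1)\big(n(1-g)-\deg V/L\big)+\operatorname{ord}E\,,
\]
where $\deg V/L=1-g$ for an immersion into $S^3$. A conformal sphere in $S^3$ is a {\em soliton sphere} \cite{BohPet11} if equality holds for some $E$ containing $1$ and $f$. For an embedding, Theorem~\ref{thm:normal} forces $E$ to be the span of $1$ and $f$. Then $n=1$, and $\operatorname{ord}E=0$ because $f$ is unbranched. The right hand side vanishes, so equality means that $f$ is totally umbilic.

\begin{corollary}
The only embedded soliton spheres in $S^3$ are the round spheres.
\end{corollary}

\subsection{The spectral curve of an embedded torus}
Let $M$ now be a torus. The {\em spectrum} $\Spec\subset\operatorname{Hom}(\pi_1M,\C^*)$ of a conformal immersion consists of the multipliers $h$ for which \eqref{eq:holomorphic} has a non-zero solution on the universal cover with $\gamma^*s=s\,h(\gamma)$. We use the following facts from \cite{BoPP09}. The spectrum is an analytic curve. Its normalization, the {\em spectral curve}, is either connected or has finite genus and two components with one end each. In the latter case, regarding $\log h$ as a harmonic $1$-form, the two ends carry branches
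\begin{equation}\label{eq:ends}
\log h=\zeta\,dz+O(1)\qquad\text{and}\qquad\log h=\zeta\,d\bar z+O(1)\,,\qquad\zeta\to\infty\,.
\end{equation}

For an embedded torus we have the cycles $a$ and $b$ which bound on the two sides. We write $h=\exp\int\xi$ for a complex harmonic form $\xi$ with periods $\xi_a$ and $\xi_b$. The forms $\<v,\Pi v\>$ and $\<v,v\>$ on $V$ can be diagonalized simultaneously, since the first is positive definite. As the second has signature $(1,1)$, the period matrix is diagonalizable with real eigenvalues
\[
\nu_-<0<\nu_+\,.
\]
These are M\"obius invariants of the torus.

\begin{theorem}\label{thm:spectrum}
Let $f:M\to S^3$ be an embedded torus.
\begin{enumerate}
\item Near the trivial multiplier the spectrum is the zero set of a holomorphic function
\[
(\xi_b-\nu_+\xi_a)^2(\xi_b-\nu_-\xi_a)^2+O(|\xi|^5)\,.
\]
Its tangents there are thus two real lines, separated by the axes $\xi_a=0$ and $\xi_b=0$.
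\item The spectrum contains uncountably many unitary multipliers.
\item The spectral curve is connected.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The multiplier $\exp\int\xi$ lies in the spectrum if and only if the operator
\[
s\mapsto ds+s\xi\mod df\,\H
\]
has a kernel on functions $s:M\to\H$. This is a holomorphic family of elliptic operators, complex linear for right multiplication by $i$. At $\xi=0$, Theorem~\ref{thm:normal} identifies the kernel with $V$ by $s=v_1-fv_2$.

Under the pairing $\int\bar\beta\wedge\theta$ of $1$-forms, the annihilator of the forms $df\,\phi+ds$ consists of the closed $\beta$ with $df\wedge\beta=0$. So the cokernel at $\xi=0$ is dual to $H^0(KL)$. Using Theorem~\ref{thm:periods}(3), we identify it with $V$ by sending $\theta$ to the vector $w$ for which
\[
\int_M\bar\beta\wedge\theta=\<A,w\>\qquad\text{for all }\omega\in H^0(KL)\,.
\]
For $\theta=(v_1-fv_2)\xi$ we get
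\[
\int_M\bar\beta\wedge\theta=\int_M\<\omega,v\>\wedge\xi=\<A,v\>\xi_b-\<B,v\>\xi_a=\<A,v\xi_b-\Pi v\xi_a\>\,.
\]
Lyapunov--Schmidt reduction therefore replaces our family, for small $\xi$, by a holomorphic family of endomorphisms
\[
v\mapsto v\xi_b-\Pi v\xi_a+O(|\xi|^2)
\]
of $V=\C^4$. Its determinant has the stated form.

(2) A closed $1$-form on the universal cover of a torus with multiplier $h\neq1$ has a primitive with the same multiplier. Hence, by way of $ds=df\,\phi$, a non-trivial multiplier $\exp\int\xi$ lies in the spectrum if and only if the operator defined by
\[
D_\xi\phi\,dA=-df\wedge(d\phi+\phi\,\xi)
\]
has a kernel. The adjoint of $D_\xi$ is $D_{-\bar\xi}$. In particular $D_{i\tau}=D+Z$ is self-adjoint when $\tau$ is a real harmonic form.

By Theorem~\ref{thm:periods}(2) there is a function $\phi$ for which $\beta=\tau+d\phi$ satisfies $df\wedge\beta=0$. Thus $D\phi\,dA=df\wedge\tau$, and $Zc=-(D\phi)\,c\,i$ for constant $c$. This is orthogonal to the kernel of $D$. By second order perturbation theory, all eigenvalues of $D_{i\tau}$ near zero are therefore of the form
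\[
-\frac{Q(\tau)}{\operatorname{area}(M)}+O(|\tau|^3)\,,\qquad Q(\tau)=(\phi,D\phi)\,.
\]
Let $A=(A_1,\tau_a)$ and $B=(B_1,\tau_b)$ be the periods of the holomorphic differential belonging to $\beta$. Integration by parts gives
\[
Q(\tau)=\Re\int_M\bar\phi\,df\wedge\tau=\Re\int_Mf\beta\wedge\tau=\Re\,(A_1\tau_b-B_1\tau_a)\,.
\]
On the other hand, for $\tau\neq0$ the bilinear relation reads
\[
\Re\,(A_1\tau_b+B_1\tau_a)>0\,.
\]
So $Q$ is positive on the axis $\tau_a=0$ and negative on the axis $\tau_b=0$. On every sufficiently small circle about $\tau=0$, the lowest of the eigenvalues near zero changes sign, and hence vanishes somewhere. This proves (2).

(3) As $D_\xi$ has index zero and adjoint $D_{-\bar\xi}$, the spectrum is invariant under $h\mapsto1/\bar h$. This involution lifts to the spectral curve. The spectrum has only countably many singular points, so by (2) the lift has a fixed point. If the spectral curve had two components, then by \eqref{eq:ends} the involution would exchange their ends. It would then exchange the components and have no fixed point.
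\end{proof}

The Novikov--Veselov flows preserve the spectrum \cite{Tai06}. Thus a torus whose spectral curve is disconnected, or whose spectrum has a non-real tangent at the trivial multiplier, remains non-embedded for as long as these flows exist.

\begin{thebibliography}{BFLPP02}

\bibitem[BHS25]{BHS25}
A.~I. Bobenko, T.~Hoffmann and A.~O. Sageman-Furnas, \emph{Compact Bonnet pairs: isometric tori with the same curvatures}, Publ. Math. IH\'ES \textbf{142} (2025), 241--293.

\bibitem[BLPP12]{BLPP12}
C.~Bohle, K.~Leschke, F.~Pedit and U.~Pinkall, \emph{Conformal maps from a $2$-torus to the $4$-sphere}, J. Reine Angew. Math. \textbf{671} (2012), 1--30.

\bibitem[BoPP09]{BoPP09}
C.~Bohle, F.~Pedit and U.~Pinkall, \emph{The spectral curve of a quaternionic holomorphic line bundle over a $2$-torus}, Manuscripta Math. \textbf{130} (2009), 311--352.

\bibitem[BP11]{BohPet11}
C.~Bohle and G.~P. Peters, \emph{Soliton spheres}, Trans. Amer. Math. Soc. \textbf{363} (2011), 5419--5463.

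\bibitem[BFLPP02]{BFLPP02}
F.~Burstall, D.~Ferus, K.~Leschke, F.~Pedit and U.~Pinkall, \emph{Conformal geometry of surfaces in $S^4$ and quaternions}, Lecture Notes in Math. 1772, Springer, 2002.

\bibitem[BuPP02]{BuPP02}
F.~Burstall, F.~Pedit and U.~Pinkall, \emph{Schwarzian derivatives and flows of surfaces}, Contemp. Math. \textbf{308} (2002), 39--61.

\bibitem[FLPP01]{FLPP01}
D.~Ferus, K.~Leschke, F.~Pedit and U.~Pinkall, \emph{Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic $2$-tori}, Invent. Math. \textbf{146} (2001), 507--593.

\bibitem[GM91]{GilMur91}
J.~Gilbert and M.~Murray, \emph{Clifford algebras and Dirac operators in harmonic analysis}, Cambridge University Press, 1991.

\bibitem[Her97]{Her97}
M.~Herzlich, \emph{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. \textbf{188} (1997), 121--133.

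\bibitem[HM14]{HijMon14}
O.~Hijazi and S.~Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. \textbf{18} (2014), 489--506.

\bibitem[HMZ01]{HMZ01}
O.~Hijazi, S.~Montiel and X.~Zhang, \emph{Dirac operator on embedded hypersurfaces}, Math. Res. Lett. \textbf{8} (2001), 195--208.

\bibitem[Hit74]{Hit74}
N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem[Kam98]{Kam98}
G.~Kamberov, \emph{Prescribing mean curvature: existence and uniqueness problems}, Electron. Res. Announc. Amer. Math. Soc. \textbf{4} (1998), 4--11.

\bibitem[KPP98]{KPP98}
G.~Kamberov, F.~Pedit and U.~Pinkall, \emph{Bonnet pairs and isothermic surfaces}, Duke Math. J. \textbf{92} (1998), 637--644.

\bibitem[LM89]{LawMic89}
H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

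\bibitem[McL00]{McL00}
W.~McLean, \emph{Strongly elliptic systems and boundary integral equations}, Cambridge University Press, 2000.

\bibitem[Mia02]{Mia02}
P.~Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

\bibitem[Pin85]{Pin85}
U.~Pinkall, \emph{Regular homotopy classes of immersed surfaces}, Topology \textbf{24} (1985), 421--434.

\bibitem[ST02]{ShiTam02}
Y.~Shi and L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. \textbf{62} (2002), 79--125.

\bibitem[Tai06]{Tai06}
I.~A. Taimanov, \emph{Two-dimensional Dirac operator and the theory of surfaces}, Russian Math. Surveys \textbf{61} (2006), 79--159.

\bibitem[Wit81]{Wit81}
E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

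\end{thebibliography}

\end{document}
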